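\documentclass{amsart}
\usepackage{amsmath,amssymb}

\def\Z{{\mathbb Z}}\def\Q{{\mathbb Q}}\def\C{{\mathbb C}}\def\A{{\mathbb A}}
\def\Gm{{\mathbb G}_m}
\def\B{{\mathcal B}}\def\T{{\mathcal T}}\def\cL{{\mathcal L}}
\def\I{{\mathcal I}}\def\cS{{\mathcal S}}\def\cC{{\mathcal C}}
\def\Gal{\operatorname{Gal}}\def\End{\operatorname{End}}\def\Gr{\operatorname{Gr}}

\newtheorem{bigtheorem}{Theorem}
\newtheorem{bigcorollary}[bigtheorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\begin{document}

\title{Hodge Theory of Links in a Thickened Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a smooth complex algebraic curve $X$, we construct a mixed Hodge structure on the completed algebra of framed links in $X\times[0,1]$, and a Galois action on its $\ell$-adic counterpart. Both descend to the HOMFLY and Kauffman bracket skein algebras. Hain's mixed Hodge structure on the Goldman Lie algebra is the classical limit.
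\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected oriented surface of finite type with fundamental group $\pi$. Write $\lambda(X)$ for the set of its free homotopy classes of loops, and $\cL_m(X)$ for the set of isotopy classes of framed oriented links with $m$ components in $X\times[0,1]$. Stacking makes $\bigoplus_m k\cL_m(X)$ an associative algebra over any commutative ring $k$. Turaev \cite{turaev} showed that it quantizes Goldman's Lie algebra $k\lambda(X)$ \cite{goldman}. In the HOMFLY quotient, the commutator of two knots is, to first order in $q-1$, the Goldman bracket of their projections multiplied by $q-q^{-1}$.

When $X$ is an algebraic curve, Hain \cite{hain:goldman} proved that the completed Goldman bracket is a morphism of mixed Hodge structures (MHS) after a Tate twist. He asked whether it is motivic, and in particular whether it has a Galois equivariant profinite version. We construct Hodge and Galois structures on the link algebra itself, to all orders in the quantization.

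Each characteristic subgroup $N$ of finite index in $\pi$ defines an ideal $\I_N$. Roughly speaking, it is generated by crossing changes, changes of framing, and the insertion into a strand of a loop belonging to $N$. (See Section~\ref{sec:completions}.) Set
$$
k\cL_m(X)^\wedge=\varprojlim_{N,r}\ k\otimes\big(\Z\cL_m(X)/\I_N^r\big).
$$
The terms with $N=\pi$ give the analogue of the $I$-adic completion used by Hain. The other terms see the finite coverings of $X$.

\begin{bigtheorem}
\label{thm:hodge}
If $X$ is a smooth complex algebraic curve, then each $\Q\cL_m(X)/\I_N^r$ has a canonical MHS. Stacking is a morphism of pro-MHS. So is the projection $\Q\cL_1(X)^\wedge\to\Q\lambda(X)^\wedge$ from knots to loops.
\end{bigtheorem}

\begin{bigtheorem}
\label{thm:galois}
If $X$ is defined over a subfield $K$ of $\C$ and has a $K$-rational point, then $\Gal(\overline K/K)$ acts continuously on each $\Z_\ell\cL_m(X)^\wedge$. Stacking is equivariant, and so is the projection from knots to loops.
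\end{bigtheorem}

Both theorems are proved for all framed tangles, with composition in place of stacking.

Let $\cS(X)$ be the HOMFLY skein algebra of type $\mathfrak{gl}_n$, or the Kauffman bracket skein algebra with $A=-q$. Complete it with respect to the ideals $\I_N^r+(q-1)^r$.

\begin{bigtheorem}
\label{thm:skein}
With rational coefficients, $\cS(X)^\wedge$ is an inverse limit of algebras in ind-MHS, in which $\log q$ is a parameter of type $(-1,-1)$. With $\ell$-adic coefficients, and with $X$ as in Theorem~\ref{thm:galois}, the Galois group acts on $\cS(X)^\wedge$ by ring automorphisms. It acts on $q$ by $q\mapsto q^{\chi}$, where $\chi$ is the cyclotomic character.
\end{bigtheorem}

The Tate twist in Hain's theorem is therefore the Hodge type of the quantization parameter.

\begin{bigcorollary}
\label{cor:faithful}
If $X$ is an affine hyperbolic curve with a rational point over a number field $K$, then $\Gal(\overline K/K)$ acts faithfully on the completed $\ell$-adic HOMFLY skein algebra of $X$. In particular, $\Gal(\overline\Q/\Q)$ acts faithfully on that of the pair of pants.
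\end{bigcorollary}

The $3$-manifold $X\times[0,1]$ has no algebraic structure. The proofs cut a link into braids, which are paths in algebraic configuration spaces, separated by maxima and minima. The relations among such words all respect the Hodge and Galois structures on braids, except for the cancellation of a maximum against a minimum. We repair that relation by tying a formal linear combination of small knots into each minimum.

\subsection{Splittings}

Let $G$ be the tannakian fundamental group of the category of graded polarizable $\Q$-MHS. As in \cite{hain:goldman}, each lift to $G$ of the weight cocharacter splits all weight filtrations at once.

\begin{bigtheorem}
\label{thm:splittings}
For fixed $N$, each such lift determines isomorphisms
$$
\varprojlim_r\ \Q\cL_m(X)/\I_N^r\ \cong\ \prod_{j\ge0}\Gr^W_{-j}\Big(\varprojlim_r\ \Q\cL_m(X)/\I_N^r\Big),\qquad m\ge 0,
$$
that respect stacking and the projection from knots to loops. The factors on the right are finite dimensional.
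\end{bigtheorem}

This is a multiplicative expansion of Kontsevich type for every surface of finite type, including closed ones.

\subsection{Earlier work and remaining questions}

The correction at the minima is the usual normalization of the Kontsevich integral. Kassel and Turaev \cite[App.~D]{kassel-turaev} used it to let Drinfeld's group $\mathrm{GT}$ act on completed tangles in a ball. Furusho \cite{furusho} and Robertson and Singh \cite{robertson-singh} studied the resulting Galois symmetries. Our Proposition~\ref{prop:extension} adapts that idea to an arbitrary surface. What is added here is the combination with the Hodge and Galois theory of the configuration spaces of a curve and of its coverings.

Multiplicative expansions for links in thickened surfaces with boundary go back to Andersen, Mattes and Reshetikhin \cite{amr}. Humbert \cite{humbert} treated the torus, and Tsuji \cite{tsuji} introduced the $I$-adic completion of the Kauffman bracket skein algebra. We know of no earlier construction of a MHS or a Galois action on these objects for a general curve.

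This paper falls short of the main open problem in the subject. That problem is the conjecture of Alekseev and Torossian \cite{at}, which would say that associators account for all solutions of the Kashiwara--Vergne problem. It has been verified in low weights \cite{naef-willwacher}, and nothing here settles it. Nor do we treat Turaev's coproduct on the HOMFLY algebra, which quantizes the cobracket studied in \cite{hain:turaev}.

\subsection{Outline}

Section~\ref{sec:tangles} presents the tangle category in terms of braids and defines its completions. Section~\ref{sec:extension} shows that symmetries of braids extend to tangles, and Section~\ref{sec:hodge} obtains such symmetries from Hodge theory and Galois theory. Theorems~\ref{thm:hodge}, \ref{thm:galois} and \ref{thm:splittings} are proved in Section~\ref{sec:proofs}. Skein algebras are treated in Section~\ref{sec:skein}.

\section{Notation and Conventions}

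The coefficient ring $k$ is a commutative $\Q$-algebra or $\Z_\ell$. If $u-1$ is nilpotent, or topologically nilpotent, and $m\in k$, we put $u^m=\sum_j\binom mj(u-1)^j$.

A {\em level} is the intersection $N$ of all subgroups of $\pi$ of index at most $d$, for some $d\ge1$. Levels are cofinal among subgroups of finite index, and their closures are characteristic in the profinite completion $\hat\pi$. We use only these $N$. We write $\Z\lambda(X)/I_N^r$ for the quotient by the image of the $r$th power of the ideal of $\Z\pi$ generated by $N-1$. These quotients define $k\lambda(X)^\wedge$.

Tangles are read from bottom to top and composed from right to left. To give a MHS on a finite dimensional $\Q$-vector space $V$ is the same as to give actions of $G(k)$ on $k\otimes V$, naturally in the $\Q$-algebra $k$.

\section{Braids and Tangles}
\label{sec:tangles}

\subsection{Words and braids}

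A {\em word} is a fully bracketed string of signs, such as $(+-)+$. Equivalently, it is a planar binary tree with signed leaves. The empty word is allowed. A {\em pointed word} has exactly one unsigned leaf $*$. If $w$ is pointed and $u$ is a word, then $w[u]$ is the result of substituting $u$ for $*$. In particular, $w[\,]$ is $w$ with $*$ deleted.

Let $F_n(X)$ be the space of $n$-tuples of distinct points of $X$, each with a non-zero tangent vector. Fix a disk $D\subset X$ with a complex coordinate $z$. Realize a word by points in the given order on the real axis of $D$, each with the vector $\partial/\partial z$. The choices involved form a contractible space.

The groupoid $\B$ has words as objects. A morphism $w\to w'$ consists of a sign preserving bijection of the leaves and a homotopy class of paths in $F_n(X)$ that induces it. Write $\B^D$ for the same groupoid with $X$ replaced by $D$. It contains:
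\begin{itemize}
\item the loop $\theta$ that turns one tangent vector once in the positive direction;
\item the positive half twist $\sigma$ of two points, with constant tangent vectors;
\item the trivial braid $\alpha:(ab)c\to a(bc)$, where $a,b,c$ are signs.
\end{itemize}

Suppose that $b:w\to w'$ is a braid between pointed words that takes $*$ to $*$, and that $\beta:u\to u'$ lies in $\B^D$. Replacing the strand $*$ by a thin copy of $\beta$, aligned with its tangent vector, gives the {\em cabling}
$$
b[\beta]:w[u]\to w'[u'].
$$
We write $b[u]$ when $\beta$ is the identity of $u$, and $w[\beta]$ when $b$ is the identity of $w$. Thus $b[\,]$ is $b$ with a strand deleted.

\subsection{A presentation of the tangle category}

Let $\T$ be the category whose objects are words and whose morphisms are isotopy classes of framed oriented tangles in $X\times[0,1]$. A sign $+$ means that the strand points upwards. Links are the endomorphisms of the empty word. A braid defines a tangle, in which a point with tangent vector $v$ has normal vector $iv$. Write $\T^D$ for the tangle category of $D$. As for braids, a morphism $t$ of $\T^D$ can be inserted at the leaf $*$ of a pointed word $w$, which gives $w[t]$.

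For each pointed word $w$ there are a cap and a cup
$$
\cap_w:w[-+]\to w[\,],\qquad \cup_w:w[\,]\to w[+-].
$$
Each is a small half circle above the real axis with constant normal vector. We omit the subscript when $w=*$, and use $\otimes$ for juxtaposition in $\T^D$. The following relations hold.

\begin{enumerate}
\item[(R1)] For every braid $b:w\to w'$ between pointed words that takes $*$ to $*$,
$$
\cap_{w'}\circ b[-+]=b[\,]\circ\cap_w,\qquad b[+-]\circ\cup_w=\cup_{w'}\circ b[\,].
$$
\item[(R2)] Caps and cups at two different unsigned leaves of a word commute.
\item[(R3)] $w[\cap\circ(\theta\otimes1)]=w[\cap\circ(1\otimes\theta)]$.
\item[(R4)] $w[Z_+]$ and $w[Z_-]$ are identities, where
$$
Z_+=(1\otimes\cap)\circ\alpha\circ(\cup\otimes1),\qquad
Z_-=(\cap\otimes1)\circ\alpha^{-1}\circ(1\otimes\cup).
$$
\end{enumerate}

For $X=D$, the next result is the description of tangles as a free ribbon category \cite{shum}. In general it is a form of the locality of skein categories; compare \cite{cooke}.

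\begin{proposition}
\label{prop:presentation}
The category $\T$ is obtained from $\B$ by adjoining the caps and cups, subject to (R1)--(R4).
\end{proposition}

\begin{proof}
Let $\cC$ be the category so presented. We construct an inverse to the functor $\cC\to\T$. Taking mates with respect to (R4) shows that the analogue of (R3) for cups holds in $\cC$.

Enlarge $\cC$ to an equivalent category by admitting all signed framed configurations as objects. If a configuration $x$ has one unsigned point, choose a path $b$ from $x$ to a pointed word $w$ and set
$$
\cap_x=b[\,]^{-1}\circ\cap_w\circ b[-+].
$$
This is independent of $b$ by (R1). Define $\cup_x$ in the same way. Conjugating by such paths shows that (R1)--(R4) hold at every configuration.

Call a tangle {\em generic} if its height function is Morse with distinct critical values. The oriented tangent vector at a critical point is horizontal; denote its negative by $v$. A small isotopy makes the curve near this point a half circle in the vertical plane through $v$. A further isotopy makes the normal vector equal to $iv$ there. The tangle is now a composite of paths, caps $\cap_x$ and cups $\cup_x$, and so defines a morphism of $\cC$.

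The first isotopy is unique up to homotopy. The second is unique up to moving full twists from one foot of the half circle to the other. So the morphism is well defined, by (R3). By (R1), it does not change under isotopies through generic tangles.

A general isotopy can be perturbed so that genericity fails only finitely often, and in one of two ways. Either two critical values cross, which is (R2), or a pair of critical points is born or dies. In the second case the tangent is horizontal at the degenerate point. Nearby, the curve therefore projects to an embedded arc in $X$, which we straighten. The curve then lies in a vertical plane with height function $\pm s^3-\tau s$, and we may take its framing normal to that plane. This is one of the two relations (R4).
\end{proof}

\subsection{Completions}
\label{sec:completions}

For a level $N$, let $P_N$ be the set of pure braids all of whose strands project to loops in $N$. Let $I_N\subset\Z\B$ and $\I_N\subset\Z\T$ be the two-sided ideals generated by the elements $b-1$ with $b\in P_N$. Put
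$$
\B_{N,r}=\Z\B/I_N^r,\qquad \T_{N,r}=\Z\T/\I_N^r.
$$
The disk has only one level, and there we write $I$, $\I$, $\B^D_r$ and $\T^D_r$. Cabling and insertion descend to these quotients. Each group of morphisms of $\T_{N,r}$ is graded by the number $m$ of closed components. For the empty word, its summands are the groups $\Z\cL_m(X)/\I_N^r$ of the introduction.

\begin{lemma}
\label{lem:finite}
For fixed ends and fixed $m$, the morphisms of $\T_{N,r}$ form a finitely generated abelian group.
\end{lemma}

\begin{proof}
Choose finitely many generators $\gamma_j$ of $N$. Call a braid {\em elementary of degree $2$} if it is conjugate to a full twist of two strands or of one tangent vector. Call it {\em elementary of degree $1$} if it moves a single point along a loop in the class of some $\gamma_j$. Modulo the braids of degree $2$, the pure braid group is $\pi^n$. So the elementary braids generate $P_N$.

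Let $V^s$ be spanned by the composites that contain factors $b^{\pm1}-1$, with $b$ elementary, of total degree at least $s$. We call these factors {\em marks}. Since $V^{2r}\subset\I_N^r$, it is enough to show that each $V^s/V^{s+1}$ is finitely generated.

Attach to a marked composite its {\em diagram}. This records the underlying oriented $1$-manifold, the positions, types and order of the marks, and the class in $\pi/N$ of each arc between marks. (On an unmarked circle it records the conjugacy class.) There are finitely many diagrams of degree $s$.

Two composites with the same diagram are related by isotopies, crossing changes, changes of framing, and multiplications of arcs by the $\gamma_j^{\pm1}$. Each such move adds a mark, or else replaces a mark of degree $1$ by one of degree $2$. The latter happens when the move alters the strand that is travelling around $\gamma_j$. In either case the two composites agree modulo $V^{s+1}$.
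\end{proof}

\section{From Symmetries of Braids to Symmetries of Tangles}
\label{sec:extension}

\begin{definition}
A {\em braid symmetry} $g$ over $k$ is a compatible family of $k$-linear automorphisms of the categories $k\otimes\B_{N,r}$ and $k\otimes\B^D_r$. They are the identity on objects, do not depend on the signs, and satisfy the following conditions.
\begin{enumerate}
\item[(S1)] They preserve the permutation underlying a braid, and $g(b[\beta])=g(b)[g(\beta)]$ for $b$ in $\B$ or $\B^D$ and $\beta$ in $\B^D$.
\item[(S2)] They preserve $I_N$ and $I$, and $g(\alpha)\equiv\alpha \bmod I$.
\item[(S3)] There is a unit $\lambda=1+2m$ of $k$, with $m\in k$, such that
$$
g(\theta)=\theta^\lambda,\qquad g(\sigma)=\sigma^\lambda:=\sigma\,(\sigma^2)^m.
$$
\end{enumerate}
\end{definition}

Given $g$, define a linear combination of long knots by
$$
\nu_g=(1\otimes\cap)\circ g(\alpha)\circ(\cup\otimes1)\ \in\ \End_{k\otimes\T^D_r}(+).
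$$
It is congruent to $1$ modulo the nilpotent ideal $\I$, by (S2), and so is invertible.

\begin{proposition}
\label{prop:extension}
The assignments
$$
b\mapsto g(b),\qquad \cap_w\mapsto\cap_w,\qquad \cup_w\mapsto w[\nu_g^{-1}\otimes1]\circ\cup_w
$$
define an automorphism $\Phi_g$ of $k\otimes\T_{N,r}$ that preserves the number of closed components. One has $\Phi_{gh}=\Phi_g\Phi_h$. If $\Phi^D_g$ denotes the corresponding automorphism for the disk, then
\begin{equation}
\label{eq:insertion}
\Phi_g(w[t])=w[\Phi^D_g(t)].
\end{equation}
\end{proposition}

\begin{proof}
We check the relations of Proposition~\ref{prop:presentation}. We use repeatedly that a small long knot slides along its strand through any braid.

For (R1), condition (S1) gives $g(b[-+])=g(b)[-+]$ and $g(b[\,])=g(b)[\,]$. Now $g(b)$ is a linear combination of braids $w\to w'$ that take $*$ to $*$, and each of them satisfies (R1). This gives the relation for caps. The relation for cups follows in the same way after sliding $\nu_g^{-1}$.

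Relation (R2) involves no braids and is clearly preserved. Relation (R3) is preserved because $g(\theta)$ is a polynomial in $\theta$.

By (S1), the image of $w[Z_+]$ is the insertion at $*$ of
$$
(1\otimes\cap)\circ g(\alpha)\circ\big((\nu_g^{-1}\otimes1)\otimes1\big)\circ(\cup\otimes1).
$$
Slide $\nu_g^{-1}$ up the first strand to the top. The result is $\nu_g^{-1}\nu_g=1$, which is the first half of (R4).

For the second half, note that (R1), (R2) and $Z_+=1$ imply that $Z_-$ is idempotent. Indeed, suppressing rebracketings,
$$
Z_-^2=(\cap\otimes\cap\otimes1)\circ(1\otimes\cup\otimes\cup).
$$
The first cup and the second cap form a copy of $Z_+$, and removing it leaves $Z_-$. So the image of $w[Z_-]$ is idempotent. It is congruent to $1$ modulo $\I_N$, and hence invertible. It is therefore the identity.

We have thus defined a functor $k\T\to k\otimes\T_{N,r}$. It takes $\I_N$ into $\I_N$ by (S2), and so factors through $k\otimes\T_{N,r}$. It preserves the number of closed components, because $g$ preserves permutations and $\nu_g$ has no closed components. Equation~\eqref{eq:insertion} holds for braids by (S1), and for caps and cups by definition. So it holds for all $t$.

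It remains to prove the group law. The functor $\Phi_g\Phi_h$ fixes the caps and acts on braids by $gh$. By \eqref{eq:insertion}, it sends $\cup_w$ to $w[\mu\otimes1]\circ\cup_w$, where $\mu=\Phi_g^D(\nu_h^{-1})\,\nu_g^{-1}$ does not depend on $w$. Applying $\Phi_g^D\Phi_h^D$ to $Z_+=1$ gives $\mu\,\nu_{gh}=1$. So $\Phi_g\Phi_h=\Phi_{gh}$. As $\Phi_1$ is the identity, each $\Phi_g$ is invertible.
\end{proof}

\section{Hodge and Galois Theory of Braids}
\label{sec:hodge}

\subsection{Background}

Let $Y$ be the complement of a normal crossings divisor $E$ in a smooth complex variety $\overline Y$. A {\em tangential base point} is a point of $\overline Y$ together with a non-zero normal vector to each branch of $E$ through it. We use three standard facts; see \cite{hain:dht,hain-zucker,kashiwara} and \cite[\S15]{deligne}.

\begin{enumerate}
\item[(H1)] For tangential base points $a$ and $b$, each truncated path module $\Q\pi(Y;a,b)/I^r$ has a graded polarizable MHS. Composition, the augmentation and the K\"unneth maps are morphisms, and $I/I^2\cong H_1(Y)$.
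\item[(H2)] Suppose that a morphism $Y\to Y'$ extends to the partial compactifications near the base points, and that its leading terms take base points to base points. Then it induces morphisms of MHS on path modules.
\item[(H3)] Let $E_0^\circ$ be the open stratum of a smooth component of $E$, and let $U$ be the complement of the zero section in its normal bundle. A tubular neighbourhood identifies base points of $U$ with tangential base points of $Y$. The induced maps from the path modules of $U$ to those of $Y$ are morphisms of MHS.
\end{enumerate}

The last fact reflects the specialization of unipotent admissible variations of MHS to nilpotent orbits on $U$.

If all the data are defined over $K\subset\C$, then $\Gal(\overline K/K)$ acts continuously on the profinite completions of the path torsors. In that case composition and the maps in (H2) and (H3) are equivariant. See \cite[\S15]{deligne}, and \cite{ihara-matsumoto} for configuration spaces.

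\subsection{Base points attached to words}

Let $X$ be a smooth curve. Fix $o\in X$ and a non-zero $\vec v\in T_oX$, both $K$-rational in the Galois case. Take $D$ to be centred at $o$, with $\partial/\partial z=\vec v$ there.

The Fulton--MacPherson space $X[n]$ \cite{fm} gives a partial compactification of $F_n(X)$ with normal crossings boundary. Its corners over $o$ are indexed by binary trees. Given a word, assign a parameter $t_\tau$ to each internal vertex $\tau$. Let $T_\tau$ be the product of the parameters from the root down to $\tau$. Put
$$
z_i=\sum_\tau T_\tau,
$$
summed over the vertices at which the path from the root to the leaf $i$ turns right. If the paths to the leaves $i<j$ separate at $\tau$, then
\begin{equation}
\label{eq:corner}
z_j-z_i=T_\tau\,\big(1+O(t)\big).
\end{equation}
The $t_\tau$ are equations for the boundary at the corner. The vectors $\partial/\partial t_\tau$, together with the tangent vector $\vec v$ at each of the $n$ points, define a tangential base point of $F_n(X)$. It depends only on $(o,\vec v)$ and the tree. For small positive $t_\tau$ we recover the configuration of Section~\ref{sec:tangles}.

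The same construction for $X=\A^1$ gives base points for $\B^D$.

\begin{proposition}
\label{prop:symmetries}
For each $\Q$-algebra $k$, the group $G(k)$ acts by braid symmetries over $k$, naturally in $k$. Here $\lambda$ is the character of $\Q(1)$. In the Galois case, $\Gal(\overline K/K)$ acts continuously by braid symmetries over $\Z_\ell$, with $\lambda=\chi$.
\end{proposition}

\begin{proof}
Let $X_N\to X$ be the covering with fundamental group $N$. Then $P_N$ is the fundamental group of the smooth variety
$$
F_n(X)\times_{X^n}X_N^n.
$$
This covering extends to an \'etale covering of the partial compactification, so the base points lift to it. A space of morphisms of $\Q\otimes\B_{N,r}$ is a finite direct sum of its truncated path modules. The sum is indexed by permutations and by lifts of the end point. By (H1) and (H2), $G$ acts on $\Q\otimes\B_{N,r}$, and it preserves permutations and $I_N$.

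In the Galois case, the morphism groups of $\Z_\ell\otimes\B_{N,r}$ are finitely generated over $\Z_\ell$. They are the quotients of the completed $\Z_\ell$-modules on the profinite path torsors by the $r$th power of the closed ideal generated by $P_N-1$. That ideal is Galois stable, because the closure of $N$ is characteristic. So the Galois group acts.

We now verify (S1). Deleting a point is a morphism $F_n(X)\to F_{n-1}(X)$, which extends to the Fulton--MacPherson spaces. By \eqref{eq:corner} it takes base points to base points. So deletion is equivariant, by (H2).

Cabling by a braid with one strand is induced by the action of $\Gm$ on a tangent vector, so it too is equivariant. For $m\ge2$ strands, consider the divisor in $X[n+m-1]$ along which the $m$ cabled points collide. A point of its punctured normal bundle $U$ consists of:
\begin{itemize}
\item a point $p\in X$ and $n-1$ further points with tangent vectors, all distinct;
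\item $m$ distinct points of the line $T_pX$, up to translation, each with a tangent vector.
\end{itemize}
A non-zero vector at $p$ identifies $\A^1$ with $T_pX$. This defines a morphism
$$
F_n(X)\times F_m(\A^1)\to U.
$$
Cabling is the induced map on paths, followed by the map in (H3). By \eqref{eq:corner}, it takes the base points of $w$ and $u$ to that of $w[u]$. All of these maps lift to the coverings of level $N$. This proves (S1).

Condition (S2) holds because the augmentations are equivariant.

For (S3), note that $\theta$ generates $\pi_1(\Gm,1)$, on which $g$ acts by $\theta\mapsto\theta^\lambda$. In the coordinate $z_2-z_1$, the braid $\sigma$ is the positive half circle from $1$ to $-1$ in $\Gm$. The squaring map takes it to $\theta$, and is injective on unipotent and on profinite path torsors. Hence $g(\sigma)=\sigma(\sigma^2)^m$ with $\lambda=1+2m$. In the Galois case $m$ lies in $\Z_\ell$, since $\chi(g)$ is odd.
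\end{proof}

\section{Proof of Theorems~\ref{thm:hodge}, \ref{thm:galois} and \ref{thm:splittings}}
\label{sec:proofs}

\subsection{Proof of Theorems~\ref{thm:hodge} and \ref{thm:galois}}

By Propositions~\ref{prop:extension} and \ref{prop:symmetries}, the group $G(k)$ acts on the category $k\otimes\T_{N,r}$. The action is natural in $k$ and compatible with changes of $N$ and $r$. By Lemma~\ref{lem:finite}, the morphisms with fixed ends and $m$ closed components form a finite dimensional representation of $G$. This is the required MHS. Composition is equivariant and is therefore a morphism of MHS. For the empty word, composition is stacking.

The same propositions give the Galois action. It is continuous because, on any given tangle, it is a polynomial expression in the action on finitely many braids.

The structures on links do not depend on $(o,\vec v)$. Given two choices, take the words based at either of them as objects. The preceding arguments apply to this larger category. The resulting action restricts to the action defined by each choice, and the two restrictions have the same endomorphisms of the empty word.

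Finally, consider the projection from knots to loops. Write a knot as a composite of braids, caps and cups. Each braid with $n$ strands projects to an element of $\pi^n$. The free homotopy class of the knot is the product of these loops, or of their inverses, in the order in which the knot traverses them. This shows that $\I_N^r$ maps into the image of $I_N^r$.

The map $F_n(X)\to X^n$ is algebraic. So $g$ acts on the projection of a braid through its action on each factor of $\pi^n$. That action commutes with products and inverses. The element $\nu_g$ projects to the trivial loop with coefficient $1$. The projection is therefore equivariant for the structure on $k\lambda(X)^\wedge$ induced by that of $k\pi^\wedge$. For $N=\pi$ this is the MHS of \cite{hain:goldman}. \qed

\subsection{Proof of Theorem~\ref{thm:splittings}}

The quotient $\I_N^s/\I_N^{s+1}$ is spanned by composites of $s$ elements of $I_N$ with braids, caps and cups. Modulo $\I_N$, the group $G$ fixes all braids, caps and cups. It acts on $I_N/I_N^2$ through first homology groups of smooth varieties, whose weights are $-1$ and $-2$. So the weights of $\I_N^s/\I_N^{s+1}$ lie between $-2s$ and $-s$.

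It follows that each weight occurs in only finitely many of these quotients. With Lemma~\ref{lem:finite}, this shows that the weight graded pieces of the limit are finite dimensional. It also shows that the limit is the product of the eigenspaces of a lifted weight cocharacter. These eigenspaces are respected by all morphisms of MHS and by tensor products. \qed

\section{Skein Algebras}
\label{sec:skein}

Set $\Lambda=k[[q-1]]$, and let a braid symmetry act on it by $q\mapsto q^\lambda$. In the Hodge case this says that $\log q$ spans a copy of $\Q(1)$. Extend $\Phi_g$ semilinearly.

The skein ideals are generated by insertions $w[t]$ of relations $t$ in the disk. By \eqref{eq:insertion}, it suffices to show that $\Phi_g^D(t)$ vanishes in the skein category of the disk over $\Lambda$. This makes sense, because $\I$ maps into the ideal generated by $q-1$ in both theories. We use the standard fact that the morphism spaces of these two categories are free of finite rank over $\Lambda$.

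\subsection{The HOMFLY algebra}

Let $U$ be the unknot with trivial framing. The relations are
$$
\sigma-\sigma^{-1}=q-q^{-1},\qquad \theta=q^n,\qquad U=\frac{q^n-q^{-n}}{q-q^{-1}},
$$
where both strands of $\sigma$ point upwards.

The first relation says that $\sigma$ is a root of $(x-q)(x+q^{-1})$. So
$$
\sigma^\lambda-\sigma^{-\lambda}=q^\lambda-q^{-\lambda}
$$
for every odd integer $\lambda=1+2m$. Modulo any power of $q-1$, both sides are linear combinations of the binomial coefficients $\binom mj$. The identity therefore holds for all $m\in k$. So $\Phi^D_g$ preserves the first relation. It preserves the second by (S3).

Closing one strand of $\sigma^{\pm1}$ gives $\theta^{\pm1}$. Closing one strand of the trivial braid gives a strand with a disjoint copy of $U$. Since $\Phi^D_g$ is a functor that commutes with insertion, the first two relations imply
$$
(q^\lambda-q^{-\lambda})\,\Phi^D_g(U)=q^{n\lambda}-q^{-n\lambda}
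$$
in $\End(+)=\Lambda$. As $q^\lambda-q^{-\lambda}$ is not a zero divisor, the third relation is preserved too.

\subsection{The Kauffman bracket algebra}

We first extend Proposition~\ref{prop:extension} to unoriented tangles. Drop the signs from all words. In the proof of Proposition~\ref{prop:presentation}, the vector $v$ at a critical point is now defined only up to sign. The two choices differ by a half turn, which gives one more relation:
\begin{enumerate}
\item[(R5)] $w[\cap\circ\sigma\circ(\theta\otimes1)]=w[\cap]$.
\end{enumerate}
Its analogue for cups follows by taking mates.

By (R1) and (R3), the braid $\sigma^2\circ(\theta^2\otimes1)$ is absorbed by $\cap$. The same is then true of its $m$th power. So
$$
\cap\circ\sigma^\lambda\circ(\theta^\lambda\otimes1)=\cap\circ\sigma\circ(\theta\otimes1)=\cap,
$$
and (R5) is preserved. The rest of the proof of Proposition~\ref{prop:extension} is unchanged.

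Put $A=-q$, $A^\lambda=-q^\lambda$ and $e=\cup\circ\cap$. The skein relations are
$$
\sigma=A+A^{-1}e,\qquad U=-A^2-A^{-2}.
$$
The endomorphisms of two points have the basis $1,e$. The element $e'=\Phi_g^D(e)$ is a unit multiple of $e$. Since $\sigma\equiv A$ modulo $e$, we have
$$
\Phi^D_g(\sigma)=A^\lambda+c\,e'
$$
for some $c\in\Lambda$.

Rotation through a right angle takes $\sigma$ to $\sigma^{-1}$ and exchanges $1$ and $e$. It is carried out by insertion and by composition with fixed tangles. Applying the image under $\Phi^D_g$ of this operation to the last identity gives
$$
\Phi^D_g(\sigma^{-1})=A^\lambda e'+c.
$$
The left side is congruent to $A^{-\lambda}$ modulo $e$. So $c=A^{-\lambda}$, and the first relation is preserved. Multiplying the two displayed identities gives
$$
\big(A^{2\lambda}+A^{-2\lambda}+\Phi^D_g(U)\big)\,e'=0,
$$
so the second is preserved too.

\subsection{Proof of Theorem~\ref{thm:skein} and Corollary~\ref{cor:faithful}}

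In both theories we have shown that $\Phi_g$ descends to a semilinear ring automorphism of
$$
\cS(X)\big/\big(\I_N^r+(q-1)^r\big).
$$
In the Hodge case this quotient is a representation of $G$, that is, an ind-MHS, and its product is equivariant. In the Galois case we obtain the stated action. This proves Theorem~\ref{thm:skein}.

For the corollary, take $r=1$. The quotient of the HOMFLY algebra is then the polynomial ring over $\Z_\ell$ on the non-trivial conjugacy classes of $\pi/N$. By Theorem~\ref{thm:galois}, the Galois group permutes the variables through its action on $\hat\pi$.

An element that acts trivially on $\cS(X)^\wedge$ therefore fixes every conjugacy class of every $\pi/N$. So it preserves every open normal subgroup of the non-abelian free profinite group $\hat\pi$. By Jarden's theorem \cite{jarden}, it acts on $\hat\pi$ by an inner automorphism. By Matsumoto's theorem \cite{matsumoto}, the outer Galois action on the geometric fundamental group of an affine hyperbolic curve over a number field is faithful. So the element is trivial. \qed

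\end{document}
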